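\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\RR{\mathbb{R}}
\renewcommand\SS{\mathbb{S}}
\DeclareMathOperator\Div{div}
\DeclareMathOperator\sech{sech}
\renewcommand\leq\leqslant
\renewcommand\geq\geqslant
\newcommand{\vect}{\mathfrak{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\lan}{\langle}
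\newcommand{\ran}{\rangle}

\begin{document}

\title[Chaos in the Euler equation in dimension three]{Chaos in the incompressible Euler equation on the three-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the unforced incompressible Euler equations can be chaotic on a closed manifold of dimension three. For an explicit family of analytic metrics on $\SS^3$ converging to the round one, the Euler flow has a compact invariant set of classical solutions on which it is conjugate to a suspension of the full shift. In particular, it has positive topological entropy. The solutions exist for all time and stay close to the Hopf field in any prescribed $C^m$ norm.

The invariant set is a continuation of a horseshoe of a heavy top, which solves the equations only in a singular limit. The infinitely many remaining modes are centrifugally unstable. Their growth rates accumulate at zero, but a coercivity estimate and a Nash--Moser iteration make up for the lack of a spectral gap.
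\end{abstract}

\maketitle

\section{Introduction}

On a closed Riemannian manifold $(M,g)$, the velocity $u$ and the pressure $P$ of an ideal fluid obey the \emph{Euler equations}
\begin{equation}\label{euler}
\partial_t u+\nabla_{u}u=-\nabla P,\qquad \Div u=0 .
\end{equation}
We write $\vect^m(M,g)$ for the space of divergence-free fields of class $C^m$. A classical solution is determined by its initial value, so one can ask which dynamical systems occur on the compact invariant subsets of this space. The question concerns the evolution of the velocity field, not the paths of the fluid particles, which can be chaotic even in a steady flow.

Much is known when the dimension of $M$ is allowed to be large. Tao \cite{Tao1} embedded every quadratic ODE that conserves a positive definite quadratic form into the Euler equations of some manifold. Building on this, Torres de Lizaur \cite{TdL} embedded a small perturbation of any flow on a closed manifold, and found horseshoes on a manifold of dimension $21$. Cardona, Miranda and Peralta-Salas \cite{CMP} then obtained Turing complete examples. All these constructions add dimensions to $M$ until the equations close exactly on a finite-dimensional space. As Tao points out, the method gives no information in dimension three.

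In dimension three, the known recurrent solutions are steady, periodic or quasiperiodic; see for instance \cite{CF,EPT,GHH,HP}. For the Navier--Stokes equations with a steady force, Cadiot \cite{Ca} has recently given a computer-assisted proof of chaos, which relies on the parabolic nature of the problem. To our knowledge, no compact invariant set of classical solutions of \eqref{euler} with positive entropy was known on any closed three-manifold.

We construct such sets on $\SS^3$, for metrics arbitrarily close to the round one. Let $\SS^3\to\SS^2\subset\RR^3$ be the Hopf fibration and $\mu$ the area form of $\SS^2$. We identify objects on $\SS^2$ with their pull-backs. Normalize the Hopf field $K$ and the standard connection form $\vartheta$ by $\vartheta(K)=1$ and $d\vartheta=\mu$. Then $g_{\SS^2}+\vartheta^2$ is the round metric of radius $2$. Given $\beta\in\RR$, $\bv\in\RR^3$ and a small $\eps$, set
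\begin{equation}\label{metric}
g_\eps=\sqrt{1+\eps\,\bv\cdot x}\;g_{\SS^2}+\frac{\big(\vartheta+\frac{\eps\beta}{2}(x_1dx_2-x_2dx_1)\big)^2}{1+\eps\,\bv\cdot x}\,.
\end{equation}
Our main result is the following.

\begin{theorem}\label{main}
There are $\beta$ and $\bv$ with the following property. For every integer $m\geq2$ there is $\eps_m>0$ such that, for all $0<\eps<\eps_m$, there is a compact set $\Sigma_\eps\subset\vect^m(\SS^3,g_\eps)$ satisfying:
\begin{enumerate}
\item the solutions of \eqref{euler} with initial value in $\Sigma_\eps$ exist for all $t\in\RR$ and stay in $\Sigma_\eps$;
\item the Euler flow on $\Sigma_\eps$ is topologically conjugate to the suspension of the full shift on two symbols under a continuous positive roof function;
\item $\sup_{u\in\Sigma_\eps}\|u-K\|_{C^m}\to0$ as $\eps\to0$.
\end{enumerate}
In particular, the Euler flow on $\Sigma_\eps$ has positive topological entropy, a dense orbit, and a dense set of periodic orbits, any two of which are joined by heteroclinic orbits.
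\end{theorem}

\begin{remark}
The regularity $m$ is arbitrary but finite, and the theorem does not cover the round metric itself. We return to these two limitations in Section \ref{sf}.
\end{remark}

The source of the chaos is a heavy top. Its state is a pair $(\gamma,\Omega)\in\RR^3\times\RR^3$, and its equations are
\begin{equation}\label{top}
\dot\gamma=\gamma\times\Omega,\qquad \dot\bq=\bq\times\Omega+(\bv-\Omega)\times\gamma,\qquad \bq:=\beta e_3-2\Omega .
\end{equation}
They preserve the energy $\cE=|\Omega|^2+\bv\cdot\gamma$ and the four-manifold
\[
\cO=\{|\gamma|=1,\ \bq\cdot\gamma=\beta\}.
\]
Theorem \ref{main} will follow from the next persistence theorem, whose proof takes up most of the paper.

\begin{theorem}\label{main2}
Assume $(\beta+1)^2\leq8$. Let $\Lambda\subset\cO\cap\{\cE=E\}$ be a compact invariant set of \eqref{top} without equilibria, which is hyperbolic for the flow on the energy level. Suppose that
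\begin{equation}\label{upright}
\gamma_3>0,\qquad|\bq-\beta\gamma|\leq\tfrac1{10},\qquad(\bv-\Omega)\cdot\gamma\geq\tfrac9{10}\qquad\text{on }\Lambda .
\end{equation}
Then, for every $m\geq2$ and all sufficiently small $\eps>0$, there are
\begin{enumerate}
\item a continuous time change $\phi_\eps^t$ of the flow of \eqref{top} on $\Lambda$,
\item a continuous injective map $\Theta:\Lambda\to\vect^m(\SS^3,g_\eps)$,
\end{enumerate}
such that $t\mapsto\Theta(\phi^t_\eps p)$ solves \eqref{euler} for every $p\in\Lambda$. Moreover, $\eps\Theta\to K$ in $C^m$ as $\eps\to0$, uniformly on $\Lambda$.
\end{theorem}

Here is an outline of the proofs. For fields that commute with $K$, the Euler equations of $g_\eps$ reduce to a system on $\SS^2$. The swirl is transported and plays the role of a density, as it does in axisymmetric flow and in the warped products of \cite{Tao2}. For swirl of size $1/\eps$, this system is a perturbation of a rotating Boussinesq system, whose linear solutions obey \eqref{top}. The analogy between linear Boussinesq flows and heavy tops is classical \cite{Do,Ho}.

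For $\eps>0$ the top excites infinitely many other modes. If these were neutral waves, they could resonate with the chaotic forcing. We therefore keep the top almost upright, with the heavy fluid above the light one. At the upright state, with $\bv=e_3$ and $b=\beta+1$, the spherical harmonics of degree $\ell$ and order $j\neq0$ have eigenvalues
\[
j\,\frac{-ib\pm\sqrt{4\ell(\ell+1)-b^2}}{2\ell(\ell+1)} .
\]
For $b^2$ slightly below $8$, the top ($\ell=1$) is barely unstable and has small homoclinic loops. The higher modes are hyperbolic, so each has a unique bounded response to a bounded forcing.

The real parts of these eigenvalues accumulate at zero. Thus there is no spectral gap of the kind used to construct invariant manifolds of the Euler equations in \cite{LZ}. We show instead that, in coordinates adapted to the level sets of the swirl, the linearized equation is coercive on the higher modes, in a norm of space and time. This gives an approximate inverse that loses finitely many derivatives and is bounded uniformly in time. A Nash--Moser iteration, in the form with a quadratic error of \cite{Ze,Ha}, then proves Theorem \ref{main2}.

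To deduce Theorem \ref{main}, we tilt $\bv$ slightly, compute a Melnikov integral in closed form, and apply a theorem of Devaney \cite{De}.

\subsection{Applications of Theorem \ref{main}}

The solutions we construct are invariant under the flow of $K$, so they descend to the quotients of $\SS^3$ by finite subgroups of that flow. They also extend trivially to Riemannian products. Moreover, the symmetry $u(t)\mapsto\lambda u(\lambda t)$, $\lambda>0$, multiplies entropy by $\lambda$. This gives:

\begin{corollary}[All dimensions]
Let $M$ be $\SS^3$, a lens space $L(n,1)$, or the product of one of these with any closed manifold. For every $m\geq2$ there is a metric on $M$ whose Euler flow has horseshoes in $\vect^m$ of arbitrarily large topological entropy.
\end{corollary}

Next, consider the binary sequences that are concatenations of the blocks $10^j$, $1\leq j\leq n$. On them, the first return of the shift to the sequences with a $1$ at the origin is the full shift on $n$ symbols. By Krieger's theorem \cite{Kr}, every ergodic automorphism of finite entropy of a Lebesgue space is isomorphic to such a shift with a suitable invariant measure. Hence a single three-manifold is universal in the following sense.

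\begin{corollary}[Symbolic and ergodic universality]
Fix $g_\eps$ as in Theorem \ref{main}. Every subshift on a finite alphabet is conjugate to the return map to a cross-section of a compact invariant set of the Euler flow on $(\SS^3,g_\eps)$. Every ergodic automorphism of finite entropy is isomorphic to such a return map, endowed with an invariant measure.
\end{corollary}

Section \ref{s1} proves Theorem \ref{main2}, assuming a linear estimate (Proposition \ref{key}) that is established in Section \ref{s2}. Theorem \ref{main} is proved in Section \ref{s3}. Section \ref{sf} discusses what remains open.

\section{Proof of Theorem \ref{main2}}\label{s1}

We first fix some notation on $\SS^2$. Integrals are taken with respect to $\frac{3}{4\pi}\mu$, so that $\int x_ix_j=\delta_{ij}$. We set
\[
X_f=x\times\nabla f,\qquad\{f,g\}=X_fg,\qquad L_i=\{x_i,\cdot\},\qquad\partial=L_3 .
\]
Then $\{A\cdot x,B\cdot x\}=(A\times B)\cdot x$, and $\int f\{g,h\}$ is invariant under cyclic permutations. Also
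\[
\nabla f\cdot\nabla g=\sum L_if\,L_ig,\qquad \Div(f\nabla g)=\sum L_i(fL_ig).
\]

Let $\bar f$ be the average of $f$ under rotations about $e_3$, and let $\tilde f=f-\bar f$. We call $f$ \emph{zonal} if $\tilde f=0$ and \emph{oscillatory} if $\bar f=0$. On oscillatory functions $\partial$ has an inverse $\partial^{-1}$. It is a weighted average of rotations, so it is bounded in every $C^j$ and Sobolev norm.

If $f$ is zonal, $f'$ denotes its derivative with respect to $x_3$, so that $\{f,\cdot\}=f'\partial$. Since $L_1f=-x_2f'$, Hadamard's lemma gives $\|f'\|_{C^j}\leq C_j\|f\|_{C^{j+2}}$.

The proof has five steps.

\subsection{Step 1: reduction to the two-sphere}

Put $v=\bv\cdot x$, $k=\sqrt{1+\eps v}$ and $c=-\beta x_3/2$, so that $g_\eps=k\,g_{\SS^2}+k^{-2}(\vartheta+\eps X_c^\flat)^2$. To two functions $r,\psi$ on $\SS^2$ we associate
\begin{equation}\label{defs}
\begin{gathered}
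\cE=\int\tfrac12k|\nabla\psi|^2+\big(r+\tfrac\eps2r^2\big)v,\qquad N=\int\{r,\psi\}\,x\in\RR^3,\\
q=\Div\big(k\nabla\psi+(1+\eps r)\nabla c\big),\\
V=(1+\eps r)v-\psi-\eps\nabla c\cdot\nabla\psi+(\cE-E)\,N\cdot x .
\end{gathered}
\end{equation}
We will solve the system
\begin{equation}\label{red}
r_t+\{\psi,r\}=0,\qquad q_t+\{\psi,q\}=\{V,r\}.
\end{equation}
The last term of $V$ is an artificial damping. It removes the neutral direction associated with the conservation of energy, and it will vanish on the solutions we construct.

For $\eps>0$, let $a=\eps^{-1}+r$. Let $u[r,\psi]$ be the vector field on $\SS^3$ that projects to $X_\psi$ and satisfies $(\vartheta+\eps X_c^\flat)(u)=k^2a$. It commutes with $K$ and preserves the volume form $\mu\wedge\vartheta$ of $g_\eps$.

\begin{lemma}\label{reduction}
Every $C^3$ solution of \eqref{red} satisfies
\begin{equation}\label{damp}
\frac{d\cE}{dt}=-(\cE-E)|N|^2 .
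\end{equation}
If $\eps>0$ and $\cE\equiv E$, then $u[r,\psi]$ solves the Euler equations of $g_\eps$.
\end{lemma}

\begin{proof}
We have $\int\psi q_t=\int\psi\{V,r\}=\int Vr_t$. Therefore
\[
\frac{d}{dt}\int\tfrac12k|\nabla\psi|^2=-\int\psi\big(q_t-\eps\Div(r_t\nabla c)\big)=-\int(V+\eps\nabla c\cdot\nabla\psi)\,r_t .
\]
Since $\int\psi r_t=0$ and $\int r_tx=N$, this gives \eqref{damp}.

The $g_\eps$-dual of $u$ is $u^\flat=a\vartheta+\omega$, where $\omega=(kX_\psi+(1+\eps r)X_c)^\flat$ is a form on $\SS^2$ with $d\omega=q\mu$. Using $i_{X_\psi}\mu=-d\psi$, we find
\[
\partial_tu^\flat+i_udu^\flat=(r_t+\{\psi,r\})\vartheta+\omega_t-\vartheta(u)\,dr-(a+q)\,d\psi .
\]
The Euler equations say that this form is exact, which on $\SS^3$ means closed. The first term vanishes. The differential of the rest is
\[
\big(q_t+\{\psi,q\}-\{\vartheta(u)-\psi,r\}\big)\mu .
\]
This is zero by \eqref{red}, because $\vartheta(u)=a+(1+\eps r)v-\eps\nabla c\cdot\nabla\psi$ and $\{a,r\}=0$.
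\end{proof}

System \eqref{red} also makes sense for $\eps=0$. In that case, for $r=\gamma\cdot x$ and $\psi=\Omega\cdot x$, we have $q=\bq\cdot x$, $\cE=|\Omega|^2+\bv\cdot\gamma$ and $N=\gamma\times\Omega$. The system becomes
\begin{equation}\label{dtop}
\dot\gamma=\gamma\times\Omega,\qquad\dot\bq=\bq\times\Omega+\big(\bv-\Omega+(\cE-E)\,\gamma\times\Omega\big)\times\gamma .
\end{equation}
Call this vector field $Y$. It is tangent to $\cO$ and agrees with \eqref{top} on $\{\cE=E\}$. We write $\phi^s$ for its flow on $\Lambda$.

If $\gamma$ is constant on a segment of an orbit in $\cO$, then $\Omega$ is parallel to $\gamma$ and is determined by $\bq\cdot\gamma=\beta$, so the orbit is an equilibrium. By compactness, there are $T_0,c_0>0$ such that
\begin{equation}\label{moves}
\operatorname{diam}\{\gamma(\phi^sp):0\leq s\leq T_0\}\geq c_0\qquad\text{for all }p\in\Lambda .
\end{equation}
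In particular, the integral of $|\dot\gamma|^2$ over any orbit segment of length $T_0$ in $\Lambda$ is at least $c_0^2/T_0$.

\subsection{Step 2: an equation on $\Lambda\times\SS^2$}

Let $\partial_s$ denote differentiation along $\phi^s$. Let $\cC^j$ be the space of functions on $\Lambda\times\SS^2$ whose derivatives of order at most $j$ with respect to $\partial_s,L_1,L_2,L_3$ exist and are continuous. Its norm $|\cdot|_j$ is the sum of the sup norms of these derivatives. A function is called smooth if it lies in every $\cC^j$. Only continuity is required across the orbits of $\Lambda$.

A \emph{state} is a triple $\fs=(\Phi,H,\alpha)$, where
\begin{itemize}
\item $\Phi:\Lambda\times\SS^2\to\SS^2\subset\RR^3$ is a family of diffeomorphisms preserving $\mu$;
\item $H$ is a zonal function on $\Lambda\times\SS^2$ with $\int H=0$;
\item $\alpha$ is a positive function on $\Lambda$.
\end{itemize}
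The map $\Phi$ places the level curves of $r$, the function $H$ moves the fluid along them, and $\alpha=ds/dt$ is the time change. Set
\[
U=H',\qquad D=\partial_s+\{H,\cdot\}=\partial_s+U\partial .
\]
The operator $D$ is a derivation of the Poisson bracket. It commutes with $\partial$ and with zonal averaging.

There is a unique function $h$ with $D\Phi=\{h,\Phi\}$ and $\int h=0$. It is given by $dh=(D\Phi\times\Phi)\cdot d\Phi$. We define
\[
r=x_3\circ\Phi^{-1},\qquad\psi=\alpha\,h\circ\Phi^{-1},\qquad Q=q\circ\Phi,\qquad W=\alpha^{-1}V\circ\Phi .
\]
Since $\Phi$ preserves brackets and integrals, \eqref{defs} becomes
\begin{equation}\label{lag}
\begin{aligned}
Q&=\sum_i\big\{\Phi_i,\ \alpha k(\Phi)\{\Phi_i,h\}+(1+\eps x_3)\{\Phi_i,c(\Phi)\}\big\},\\
W&=\frac{(1+\eps x_3)v(\Phi)+(\cE-E)N\cdot\Phi}{\alpha}-h-\eps\sum_i\{\Phi_i,c(\Phi)\}\{\Phi_i,h\},\\
\cE&=\int\tfrac12\alpha^2k(\Phi)\sum_i\{\Phi_i,h\}^2+\big(x_3+\tfrac\eps2x_3^2\big)v(\Phi),\\
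N&=\alpha\int\{x_3,h\}\,\Phi .
\end{aligned}
\end{equation}

With $\partial_t=\alpha\partial_s$, every function $f$ satisfies $(f_t+\{\psi,f\})\circ\Phi=\alpha D(f\circ\Phi)$. So the first equation of \eqref{red} holds automatically, and the second says that
\[
F:=DQ+\partial W
\]
vanishes. Let $J=\bar Q-\beta x_3$. Then $\bar F=\partial_sJ$, which expresses Kelvin's circulation theorem. It therefore suffices to solve
\begin{equation}\label{goal}
\cR(\fs):=(\tilde F,J)=0 .
\end{equation}

The top provides a reference state $\fs^0=(\Phi^0,U^0x_3,1)$. Here $\Phi^0$ is the rotation of smallest angle taking $e_3$ to $\gamma$, and $U^0$ is the function on $\Lambda$ for which $h=\Omega\cdot\Phi^0$. It exists because two linear stream functions that both transport $\gamma\cdot x$ differ by a multiple of $\gamma\cdot x$. The state $\fs^0$ is smooth and solves \eqref{goal} for $\eps=0$. Hence
\begin{equation}\label{start}
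|\cR(\fs^0)|_j\leq C_j\eps .
\end{equation}

\subsection{Step 3: the linearized equation}

An \emph{increment} is a triple $\fv=(\zeta,\eta,\kappa)$, with $\zeta$ oscillatory, $\eta$ zonal of zero mean, and $\kappa$ a function on $\Lambda$. It acts on states by
\[
\fs\oplus\fv=(\Phi\circ\exp X_\zeta,\ H+\eta,\ \alpha+\kappa),
\]
where $\exp$ is the time-one map on $\SS^2$, taken for each $p\in\Lambda$. Let $\delta$ denote the derivative of a quantity along $\fs\oplus\tau\fv$ at $\tau=0$. Put
\[
\rho=\partial\zeta,\qquad w=D\zeta+\eta,\qquad\text{so that}\qquad D\rho=\partial w .
\]

We have $\delta\Phi=\{\zeta,\Phi\}$. Differentiating $D\Phi=\{h,\Phi\}$ and using the Jacobi identity gives $\delta h=\{\zeta,h\}+w$. Also, $\delta x_3=0=\{\zeta,x_3\}+\rho$. The formulas \eqref{lag} are equivariant when $\Phi$, $h$ and $x_3$ are all composed with one area-preserving map. It follows that
\[
\delta Q=\{\zeta,Q\}+Q_1,\qquad\delta W=\{\zeta,W\}+W_1,
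\]
where $Q_1$ and $W_1$ are obtained from \eqref{lag} by freezing $\Phi$ and varying $(x_3,h,\alpha)$ in the direction $(\rho,w,\kappa)$. For example,
\[
Q_1=\sum_i\big\{\Phi_i,\ k(\Phi)\{\Phi_i,\alpha w+\kappa h\}+\eps\rho\{\Phi_i,c(\Phi)\}\big\}.
\]

\begin{lemma}\label{lin}
Let $G=\partial^{-1}\tilde Q$, and set
\[
\cA=Q_1+\{G,\rho\},\qquad\cB=W_1+\{w,G\}-\bar Q'w-\bar W'\rho .
\]
Then
\[
\delta J=\bar\cA,\qquad\delta F=D\cA+\partial\cB+\{\zeta,F\}+\{\rho,\partial^{-1}\tilde F\}.
\]
\end{lemma}

\begin{proof}
The first identity follows from
\[
\{\zeta,Q\}=-\bar Q'\rho+\partial\{\zeta,G\}+\{G,\rho\},
\]
in which the first two terms are oscillatory. Since $D$ and $\partial$ are derivations of the bracket,
\begin{align*}
\delta F&=D\,\delta Q+\{\eta,Q\}+\partial\,\delta W\\
&=DQ_1+\partial W_1+\{w,Q\}+\{\rho,W\}+\{\zeta,F\}.
\end{align*}
Now $\{w,Q\}=-\bar Q'\partial w+\{w,\partial G\}$. The definition of $F$ gives $\tilde W=\partial^{-1}\tilde F-DG$. Using $D\rho=\partial w$, we obtain
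\[
\{\rho,W\}=-\bar W'\partial\rho+\{\rho,\partial^{-1}\tilde F\}+D\{G,\rho\}+\{\partial w,G\}.
\]
Adding these expressions proves the second identity.
\end{proof}

The point of the lemma is the treatment of $\{\rho,\tilde W\}$. This term differentiates $\rho$ across the level curves, and our energy estimate would not control it directly. Up to the residual, it has been absorbed into $D\cA+\partial\cB$.

When inverting the linearization, we fix the freedom of sliding along the orbits by choosing
\begin{equation}\label{kappa}
\kappa=\dot\gamma\cdot\int\rho\,\Phi ,
\end{equation}
where $\dot\gamma=\gamma\times\Omega$ is a given function on $\Lambda$. Then $\cA$ and $\cB$ become linear operators in $(\rho,w)$, acting at each $p\in\Lambda$ separately.

To describe them, call an operator \emph{elementary} if it has the form $f\mapsto a_1f$ or $f\mapsto a_1\int a_2f$. Note that $\cA$ is a divergence, and that $\Div Z=\sum L_i(Z\cdot X_{x_i})$ for every vector field $Z$. After integrating by parts in the variation of $N$, we see that $\cA=\sum L_i\cA_i$, and that
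\begin{equation}\label{structure}
\cA_i,\ \cB\ \text{ are finite sums of elementary operators applied to }\rho,\ w,\ L_jw .
\end{equation}
Let $\ba=\ba(\fs,\eps)$ be the list formed by the constant $1$, the function $U$, and the coefficients $a_1,a_2$ of all these operators. Let $\ba^0=\ba(\fs^0,0)$.

We consider the linear system
\begin{equation}\label{L}
\begin{aligned}
D\rho-\partial w&=\partial f_1,\\
D\xi+\partial\cB(\rho,w)&=\partial f_2,\\
\xi-\cA(\rho,w)&=f_3 .
\end{aligned}
\end{equation}
The unknown is $y=(\rho,w,\xi)$, with $\rho,\xi$ oscillatory and $\int w=0$. The source is $f=(f_1,f_2,f_3)$, with $\int f_3=0$.

\begin{proposition}\label{key}
For every $m_*\geq5$ there are $\sigma,C>0$ with the following property. If $\ba$ and $f$ are smooth and $|\ba-\ba^0|_3\leq\sigma$, then \eqref{L} has a solution $y\in\cC^{m_*}$ with
\[
|y|_j\leq C\big(|f|_{j+7}+|\ba|_{j+7}|f|_3\big),\qquad0\leq j\leq m_* .
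\]
\end{proposition}

The proof is given in Section \ref{s2}. Apply the proposition with $f=(0,-\partial^{-1}\tilde F,J)$, and define an increment $\fv(\fs)$ by $\zeta=\partial^{-1}\rho$, $\eta=\bar w$ and \eqref{kappa}. The first equation of \eqref{L} gives $w=D\zeta+\eta$. By Lemma \ref{lin}, $\delta J=-J$, and $\delta\tilde F+\tilde F$ is the oscillatory part of $\{\zeta,F\}+\{\rho,\partial^{-1}\tilde F\}$. Writing $d\cR[\fv]$ for $\delta\cR$, we conclude that
\begin{equation}\label{quaderr}
\big|\cR(\fs)+d\cR[\fv(\fs)]\big|_j\leq C|\fv(\fs)|_{j+2}\,|\cR(\fs)|_{j+2} .
\end{equation}

\subsection{Step 4: the iteration}

The quantities $\cR$ and $\ba$ are built from $\fs$ by products, compositions with fixed smooth functions, and linear operations that lose a bounded number of derivatives. Moreover, $\Phi_\tau=\Phi\circ\exp\tau X_\zeta$ solves the linear transport equation $\partial_\tau\Phi_\tau=\{\zeta,\Phi_\tau\}$. The usual product and interpolation inequalities (see \cite[Part II]{Ha}), together with Gronwall's lemma, therefore give an integer $d\geq2$ for which the following estimates hold uniformly for small $\eps$.

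First, if $|\fs-\fs^0|_d\leq\frac12$ and $|\fv|_2\leq\frac14$, then
\begin{equation}\label{tame1}
\begin{gathered}
|\cR(\fs)|_j+|\ba|_j\leq C_j(1+|\fs|_{j+d}),\qquad|\ba-\ba^0|_3\leq C(|\fs-\fs^0|_d+\eps),\\
|\fs\oplus\fv|_j\leq C_j(1+|\fs|_j+|\fv|_{j+1}).
\end{gathered}
\end{equation}
Second, fix $l=m+2d$ and suppose that $|\fs-\fs^0|_{l+d}\leq\frac14$. Then every increment satisfies $|d\cR[\fv]|_l\leq C|\fv|_{l+d}$. If $|\fv|_{l+d+1}$ is small, then also
\begin{equation}\label{tame2}
\begin{gathered}
|\fs\oplus\fv-\fs^0|_{l+d}\leq|\fs-\fs^0|_{l+d}+C|\fv|_{l+d+1},\\
|\fs\oplus\fv-\fs|_l\leq C|\fv|_{l+d+1},\\
\big|\cR(\fs\oplus\fv)-\cR(\fs)-d\cR[\fv]\big|_l\leq C|\fv|_{l+d+1}^2 .
\end{gathered}
\end{equation}
For the first line one transports $\Phi-\Phi^0$ and $\Phi^0$ separately. The last line is Taylor's formula in $\tau$.

We take $d$ large enough that Proposition \ref{key} and \eqref{tame1} also give
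\begin{equation}\label{tame3}
|\fv(\fs)|_j\leq C\big(|\cR(\fs)|_{j+d}+|\fs|_{j+d}|\cR(\fs)|_d\big),\qquad j\leq m_* ,
\end{equation}
whenever $|\fs-\fs^0|_d+\eps\leq\sigma'$. Here $\sigma'\in(0,\frac14)$ depends on $m_*$, but $d$ does not. We set $m_*=l+32d$.

Let $S_\theta$, $\theta\geq1$, be the product of smooth cut-offs to frequencies $O(\theta)$ in $s$ and in $x$. The first is a convolution along the flow, and the second is a function of $\Delta$. These operators map increments to smooth increments, and for $j\leq j'$ they satisfy
\[
|S_\theta f|_{j'}\leq C\theta^{j'-j}|f|_j,\qquad|f-S_\theta f|_j\leq C\theta^{j-j'}|f|_{j'} .
\]

Start from $\fs_0=\fs^0$ and $\theta_0=(C_l\eps)^{-1/(14d)}$, with $C_l$ as in \eqref{start}. Define
\[
\fv_n=\fv(\fs_n),\qquad\fs_{n+1}=\fs_n\oplus S_{\theta_n}\fv_n,\qquad\theta_{n+1}=\theta_n^{3/2}.
\]
Put $R_n=|\cR(\fs_n)|_l$ and $B_n=1+|\fs_n|_{m_*}$. We claim that, for small $\eps$ and all $n$,
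\begin{equation}\label{ind}
R_n\leq\theta_n^{-14d},\qquad B_n\leq\theta_n^{7d},\qquad|\fs_n-\fs^0|_{l+d}\leq\sum_{i<n}\theta_i^{-10d}.
\end{equation}
This holds for $n=0$, because $\theta_0\to\infty$ as $\eps\to0$.

Assume \eqref{ind} for some $n$, and write $\theta=\theta_n$. By the third inequality, $\fv_n$ is defined. By \eqref{tame1} and \eqref{tame3},
\[
|\fv_n|_{l-d}\leq CR_n,\qquad|\fv_n|_{m_*-2d}+|\cR(\fs_n)|_{m_*-d}\leq CB_n .
\]
Consequently
\begin{gather*}
|S_\theta\fv_n|_{l+d+1}\leq C\theta^{3d}R_n\leq C\theta^{-11d},\\
|\fv_n-S_\theta\fv_n|_{l+d}\leq C\theta^{-29d}B_n\leq C\theta^{-22d}.
\end{gather*}
Splitting $\cR(\fs_n)$ in the same way, we get $|\fv_n|_{l+2}+|\cR(\fs_n)|_{l+2}\leq C\theta^{-11d}$.

The new residual $\cR(\fs_{n+1})$ is the sum of three terms: the Taylor remainder in \eqref{tame2}, the error in \eqref{quaderr}, and $d\cR[S_\theta\fv_n-\fv_n]$. Each is at most $C\theta^{-22d}$ in $\cC^l$. Hence, for $\theta_0$ large,
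\[
R_{n+1}\leq C\theta^{-22d}\leq\theta_{n+1}^{-14d},\qquad B_{n+1}\leq C\theta^{3d}B_n\leq C\theta^{10d}\leq\theta_{n+1}^{7d}.
\]
The third inequality of \eqref{ind} follows from \eqref{tame2}. This proves the claim.

By \eqref{tame2}, the states $\fs_n$ converge in $\cC^l$ to a limit $\fs$ with $\cR(\fs)=0$, and $|\fs-\fs^0|_l\to0$ as $\eps\to0$. The limit $\Phi$ preserves $\mu$ and is $C^1$-close to $\Phi^0$, so it is again a family of diffeomorphisms.

\subsection{Step 5: the conjugacy}

Let $r,\psi$ be the functions associated with $\fs$, and let $\phi_\eps^t$ be the time change of $\phi^s$ given by $ds/dt=\alpha$. Along each orbit, $(r,\psi)$ solves \eqref{red}.

The vector $N$ is uniformly close to $\dot\gamma$, so \eqref{moves} gives $\int_{-\infty}^0|N|^2dt=\infty$. Since $\cE$ is bounded as $t\to-\infty$, equation \eqref{damp} forces $\cE\equiv E$. By Lemma \ref{reduction}, the map $\Theta=u[r,\psi]$ sends the orbits of $\phi^t_\eps$ to solutions of \eqref{euler}. It is continuous into $\vect^m$, and $\eps\Theta=K+O(\eps)$.

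It remains to prove that $\Theta$ is injective. The field $\Theta(p)$ determines the vectors $\int rx$ and $\int\psi x$. As $\eps\to0$, these converge uniformly to $\gamma(p)$ and $\Omega(p)$. Suppose that $\Theta(p)=\Theta(p')$. By uniqueness for \eqref{euler}, the distance between $\phi_\eps^tp$ and $\phi_\eps^tp'$ is then $o(1)$, uniformly in $t\in\RR$.

A hyperbolic set without equilibria is expansive in the sense of \cite{BW}. Thus, given $\tau_0>0$, for small $\eps$ we must have $p'=\phi^\tau p$ with $|\tau|<\tau_0$. If $\tau\neq0$, the solution through $\Theta(p)$ is periodic, and it takes all its values on the orbit segment between $p$ and $p'$. The range of $\gamma$ along the whole orbit of $p$ then has diameter at most $C\tau_0+o(1)$. This contradicts \eqref{moves} if $C\tau_0<c_0/2$. So $p=p'$, and Theorem \ref{main2} is proved.

\section{Proof of Proposition \ref{key}}\label{s2}

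Until the last paragraph of this section we work along one orbit of $\Lambda$, so that all functions are defined on $\RR\times\SS^2$. The constants do not depend on the orbit.

Let $\|\cdot\|$ and $\lan\cdot,\cdot\ran$ be the norm and inner product of $L^2(\RR\times\SS^2)$, and let $|\nabla|=(-\Delta)^{1/2}$. For unknowns and sources we use the norms
\begin{align*}
\|y\|_0&=\|\rho\|+\|\nabla w\|+\big\||\nabla|^{-1}\xi\big\|,\\
[f]_0&=\|\nabla f_1\|+\|f_2\|+\big\||\nabla|^{-1}f_3\big\| .
\end{align*}

\subsection{The system at the reference state}

Suppose that $\ba=\ba^0$. Then $\Phi^0$ is a rotation, $U^0$ does not depend on $x$, and $\cE=E$. The functions
\[
h=\Omega\cdot\Phi^0,\qquad Q=\bq\cdot\Phi^0,\qquad W=(\bv-\Omega)\cdot\Phi^0
\]
are linear in $x$, and so is $G$. Brackets with linear functions preserve the degree of spherical harmonics. Furthermore, $\kappa$ and the variation of $\cE$ depend only on the degree one parts of $\rho$ and $w$, and they contribute to $\cA$ and $\cB$ only in degree one. So \eqref{L} decouples according to the degree.

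\begin{lemma}\label{one}
In degree one, for every $f\in L^2$, the reference system has a unique solution in $L^2$. It satisfies $\|y\|_0\leq C[f]_0$.
\end{lemma}

\begin{proof}
The third equation of \eqref{L} reads
\[
\xi=-2(w+\kappa h)+\{G,\rho\}+f_3,
\]
and it determines $w$. What remains is a linear ODE for $(\rho,\xi)\in\RR^4$, with a forcing of $L^2$ norm at most $C[f]_0$. We now identify its homogeneous part.

An increment of degree one keeps $\Phi$ a rotation and $H$ linear. For any such state, at $\eps=0$, we have $r=\gamma\cdot x$ and $\psi=\Omega\cdot x$ for some vectors $\gamma,\Omega$. If $Y_\gamma,Y_\bq$ denote the right-hand sides of \eqref{dtop}, then
\[
\alpha\,\partial_s\gamma=Y_\gamma,\qquad\alpha F=(\alpha\,\partial_s\bq-Y_\bq)\cdot\Phi,\qquad J=(\bq\cdot\gamma-\beta)x_3 .
\]
By Lemma \ref{lin}, a solution of the homogeneous system is an increment with $\delta F=\delta J=0$. The corresponding variation $Z=(\delta\gamma,\delta\Omega)$ is given by
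\[
\rho=\delta\gamma\cdot\Phi^0,\qquad w+\kappa h=\delta\Omega\cdot\Phi^0 ,
\]
and \eqref{kappa} says that $\kappa=\dot\gamma\cdot\delta\gamma$. Differentiating the three identities above, we find that $Z$ is tangent to $\cO$ and satisfies
\begin{equation}\label{ode}
\partial_sZ=dY(Z)-(\dot\gamma\cdot\delta\gamma)\,Y .
\end{equation}
The map $(\rho,\xi)\mapsto Z$ is injective. It is therefore an isomorphism onto $T\cO$, uniformly bounded together with its inverse, and it conjugates the homogeneous ODE to \eqref{ode}.

Equation \eqref{ode} preserves the subbundles $\RR Y\subset\ker d\cE\subset T\cO$. On $\RR Y$ it reduces to the scalar equation $\partial_sz=-|\dot\gamma|^2z$. By \eqref{damp}, it induces the same equation on $T\cO/\ker d\cE$. This scalar equation is a uniform exponential contraction, by \eqref{moves}. On $\ker d\cE/\RR Y$ it induces the linear Poincar\'e flow of $\Lambda$, which has an exponential dichotomy by hypothesis.

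Thus \eqref{ode} is block triangular, with bounded coefficients, and each diagonal block has an exponentially decaying Green's function. Solving the blocks in turn proves the lemma.
\end{proof}

In degrees at least two, the reference operators are
\[
\cA^0=\Delta w+\{G,\rho\},\qquad\cB^0=-(\beta+1)w+\{w,G\}-\bar W'\rho .
\]
By \eqref{upright}, we have $\bar W'=(\bv-\Omega)\cdot\gamma\geq\frac9{10}$ and $|\nabla G|\leq|\bq-\beta\gamma|\leq\frac1{10}$. In these degrees, moreover, $6\|w\|^2\leq\|\nabla w\|^2$. Hence
\begin{equation}\label{coercive}
\begin{aligned}
-\lan w,\cA^0\ran-\lan\rho,\cB^0\ran&=\|\nabla w\|^2+\big\lan\rho,\ \bar W'\rho+(\beta+1)w-2\{w,G\}\big\ran\\
&\geq\|\nabla w\|^2+\tfrac9{10}\|\rho\|^2-\Big(\sqrt{\tfrac86}+\tfrac15\Big)\|\rho\|\|\nabla w\|\\
&\geq\tfrac15\big(\|\nabla w\|^2+\|\rho\|^2\big).
\end{aligned}
\end{equation}
This is where the instability of the upright state is used.

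\subsection{Square integrable sources}

Let $(\mathrm L_n)$ denote the truncation of \eqref{L} in which the unknowns and the equations are projected onto spherical harmonics of degree at most $n$. We allow $n=\infty$.

\begin{lemma}\label{basic}
If $\sigma$ is small, then every solution of $(\mathrm L_n)$ with $\rho,\xi\in H^1$ and $\nabla w\in L^2$ satisfies
\[
\|y\|_0\leq C[f]_0,
\]
with $C$ independent of $n$. For $n<\infty$ and $f\in H^\infty$, there is a solution in $H^\infty$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the projection onto degree one, and $\Pi'$ the projection onto degrees $2,\dots,n$. Write $U^1=U-U^0$, and note that $U^1\partial=\partial U^1$.

We move to the source the terms $\cA-\cA^0$ and $\cB-\cB^0$, and all the blocks of the operator $U^1$ except $\Pi'U^1\Pi'$. Call the new source $f^*$. By \eqref{structure}, the first two terms contribute at most $C\sigma\|y\|_0$ to its norm. The same is true of the blocks of $U^1$, because each contains a factor $\Pi$, which is smoothing in $x$. So
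\[
[f^*]_0\leq[f]_0+C\sigma\|y\|_0 .
\]

The system now splits into two parts. The degree one part is bounded by $C[f^*]_0$, by Lemma \ref{one}. The other part, which we again denote by $(\rho,w,\xi)$, solves \eqref{L} with source $\Pi'f^*$ and operators $\cA^0$, $\cB^0$ and $D'=\Pi'D\Pi'$.

The operators $D'$ and $\partial^{-1}$ are skew-symmetric and commute. Therefore $\lan D'\rho,\partial^{-1}\xi\ran=\lan\partial^{-1}\rho,D'\xi\ran$. Inserting the three equations into this identity gives
\[
-\lan w,\cA^0\ran-\lan\rho,\cB^0\ran=\lan f_1^*,\xi\ran-\lan\rho,f_2^*\ran+\lan w,f_3^*\ran .
\]
The third equation also bounds $\||\nabla|^{-1}\xi\|$ by $C(\|\nabla w\|+\|\rho\|+[f^*]_0)$. By \eqref{coercive}, this part is bounded by $C[f^*]_0$ as well. Absorbing $C\sigma\|y\|_0$ proves the estimate.

Now let $n<\infty$. We may take $f_1,f_2$ oscillatory. We first solve the reference system, for which only degrees $2,\dots,n$ remain to be treated. After a translation of $w$, we may assume $f_1=0$.

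Consider the Hilbert space of pairs $(\rho,w)\in L^2$ in these degrees, with $\rho$ oscillatory and $D\rho=\partial w$. By \eqref{coercive} and the Lax--Milgram lemma, it contains a pair $(\rho,w)$ such that
\[
\lan\hat w,\cA^0(\rho,w)+f_3\ran+\lan\hat\rho,\cB^0(\rho,w)-f_2\ran=0
\]
for all $(\hat\rho,\hat w)$ in the same space. Taking $\hat\rho=0$ and $\hat w$ zonal shows that $\xi:=\cA^0+f_3$ is oscillatory. Taking $(\hat\rho,\hat w)=(\partial\zeta,D\zeta)$ gives the second equation of \eqref{L}.

For finite $n$, the system defines a bounded operator $H^1\times L^2\times H^1\to L^2$. The estimate just proved holds uniformly along the segment joining the reference operator to the actual one. The equations then bound $\partial_s\rho$ and $\partial_s\xi$, with constants depending on $n$. So the method of continuity gives a solution.

Finally, the dependence of $\cA$ on $w$ is a small perturbation of $\Delta$. Hence the third equation can be solved for $w$, and $(\mathrm L_n)$ is an ODE whose coefficients have bounded derivatives of all orders. The solution therefore lies in $H^\infty$.
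\end{proof}

\subsection{Higher derivatives}

Let $T=1-\nu^2\partial_s^2-\Delta$, with $\nu\in(0,1]$ to be chosen. Set
\[
\|y\|_j=\|T^{j/2}y\|_0,\qquad[f]_j=[T^{j/2}f]_0 .
\]
The operator $T$ commutes with $\partial_s$, with the $L_i$, with zonal averaging and with the truncation.

Let $j\leq m_*+8$ be even, and let $y\in H^\infty$ solve $(\mathrm L_n)$. Then $T^{j/2}y$ solves $(\mathrm L_n)$ with source
\[
T^{j/2}f+\Big(-[T^{j/2},U]\rho,\ \ -[T^{j/2},U]\xi-[T^{j/2},\cB](\rho,w),\ \ [T^{j/2},\cA](\rho,w)\Big).
\]
Expand the commutators by the Leibniz rule. By \eqref{structure}, those with $\cA$ and $\cB$ contribute at most $C\sum_{i=1}^j|\ba|_i\|y\|_{j-i}$ to the norm $[\,\cdot\,]_0$. For the elementary operators of integral type, one first moves the derivatives in $x$ onto the kernel. The terms in which $j$ derivatives in $s$ fall on the unknown then cancel.

The commutators with $U$ do contain terms of top order. In these, exactly one of the derivatives $\nu\partial_s,L_i$ falls on $U$. Since $U^0$ does not depend on $x$, that factor is $O(\nu+\sigma)$. The remaining $j-1$ derivatives fall on $\rho$ or $\xi$, and the norm $[\,\cdot\,]_0$ costs one more. Lemma \ref{basic} therefore gives
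\begin{equation}\label{shear}
\|y\|_j\leq C[f]_j+C_j(\nu+\sigma)\|y\|_j+C_{j,\nu}\sum_{i=1}^j|\ba|_{i+1}\|y\|_{j-i},
\end{equation}
with $C_j$ independent of $\nu$.

Choose $\nu$ and $\sigma$, depending on $m_*$, so that $C_j(\nu+\sigma)\leq\frac12$. By interpolation, the last sum is at most
\[
C\big(|\ba|_2\|y\|_{j-1}+|\ba|_{j+1}\|y\|_0\big).
\]
Since $|\ba|_2$ is bounded, a further interpolation absorbs $\|y\|_{j-1}$. We obtain
\begin{equation}\label{sob}
\|y\|_j\leq C\big([f]_j+|\ba|_{j+1}[f]_0\big),\qquad j\leq m_*+8\text{ even}.
\end{equation}

The constant does not depend on $n$. Passing to a weak limit, we get a solution of \eqref{L} satisfying \eqref{sob}, and it is unique by Lemma \ref{basic}. By density and uniqueness, \eqref{sob} also applies to solutions whose source has only finite regularity.

\subsection{Bounded sources}

We must now pass from square integrable functions of $s$ to bounded ones. Exponential weights are not available without a spectral gap, so we use cut-offs instead.

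Let $\chi$ be smooth, supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. Put $\chi_R(s)=\chi(s/R)$ for $R\geq1$. Suppose that $y$ solves \eqref{L} with a source that vanishes for $|s|\leq R$. Since $\cA$ and $\cB$ act at fixed $s$, the function $\chi_Ry$ solves \eqref{L} with source
\begin{equation}\label{cut}
(\partial_s\chi_R)\,\big(\partial^{-1}\rho,\ \partial^{-1}\xi,\ 0\big).
\end{equation}
By \eqref{sob}, for even $j\leq m_*+6$,
\begin{equation}\label{far}
\|\chi_Ry\|_j\leq\frac CR\big(\|y\|_{j+2}+|\ba|_{j+1}\|y\|_2\big).
\end{equation}

Let $f$ be smooth and compactly supported. Use a dyadic partition of unity to write $f=\sum_{i\geq0}f^{(i)}$. Here $f^{(0)}$ is supported in $|s|\leq4$, and $f^{(i)}$ is supported in $2^i\leq|s|\leq2^{i+2}$ for $i\geq1$. Then
\[
[f^{(i)}]_j\leq C2^{i/2}|f|_{j+1}.
\]
Let $y^{(i)}$ be the corresponding solutions. For $i\geq1$, estimates \eqref{sob} and \eqref{far} give
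\[
\|\chi_{2^i}y^{(i)}\|_j\leq C2^{-i/2}\big(|f|_{j+3}+|\ba|_{j+3}|f|_3\big).
\]
The term $y^{(0)}$ is estimated directly by \eqref{sob}.

Sum over $i$ and apply the Sobolev embedding on $[-1,1]\times\SS^2$. Since the origin of $s$ is arbitrary, we obtain the bound in sup norms
\begin{equation}\label{sup}
|y|_j\leq C\big(|f|_{j+7}+|\ba|_{j+7}|f|_3\big),\qquad j\leq m_*+1 .
\end{equation}
The four additional derivatives account for the embedding (two), the norm of $\xi$ (one) and parity (one).

For a general smooth bounded $f$, apply \eqref{sup} to $\chi_Rf$ and let $R\to\infty$. The Arzel\`a--Ascoli theorem gives a solution satisfying \eqref{sup} for $j\leq m_*$, whose derivatives of order $m_*$ are uniformly Lipschitz.

This solution is the only one bounded in $C^{m_*}$. Indeed, if $y$ is such a solution with $f=0$, then \eqref{cut} and Lemma \ref{basic} give $\|\chi_Ry\|_0\leq CR^{-1/2}$. Letting $R\to\infty$ shows that $y=0$.

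Finally, let $y_p$ be the bounded solution along the orbit of $p\in\Lambda$. By uniqueness, $y_{\phi^sp}(0,\cdot)=y_p(s,\cdot)$. If $p_n\to p$, the coefficients and the sources converge locally uniformly with all their derivatives. Compactness and uniqueness then imply that $y_{p_n}\to y_p$ locally in $C^{m_*}$. Thus $y(p,x):=y_p(0,x)$ belongs to $\cC^{m_*}$ and solves \eqref{L} on $\Lambda\times\SS^2$. This proves Proposition \ref{key}.

\section{Proof of Theorem \ref{main}}\label{s3}

We need a horseshoe of the top that satisfies \eqref{upright}. We use the following result.

\begin{theorem}[Devaney \cite{De}]\label{devaney}
Consider an analytic Hamiltonian system with two degrees of freedom, and an equilibrium with eigenvalues $\pm\lambda\pm i\omega$, where $\lambda\omega\neq0$. Suppose that its stable and unstable manifolds meet along a homoclinic orbit, transversally within the energy level. Then every neighbourhood of the closure of this orbit contains a compact invariant subset of that level which is hyperbolic, and on which the flow is a suspension of the full shift on two symbols.
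\end{theorem}

The top is Hamiltonian. Indeed, in the variables $\gamma$ and $\mathbf n=\bq-\gamma$, and with $\mathcal H=-\cE$, equations \eqref{top} take the Lie--Poisson form
\[
\dot\gamma=\gamma\times\partial_{\mathbf n}\mathcal H,\qquad\dot{\mathbf n}=\mathbf n\times\partial_{\mathbf n}\mathcal H+\gamma\times\partial_\gamma\mathcal H ,
\]
and $\cO$ is a symplectic leaf. We take
\[
\bv=e_3+\delta e_1,\qquad b:=\beta+1\in(2,\sqrt8),\qquad\lambda:=\tfrac14\sqrt{8-b^2},
\]
where $\delta$ now denotes a small parameter.

\subsection{The symmetric top}

Let $\delta=0$. In terms of $z=\gamma_1+i\gamma_2$ and $\Omega_\perp=\Omega_1+i\Omega_2$, the horizontal components of \eqref{top} are
\begin{equation}\label{hor}
\dot z=i(\gamma_3\Omega_\perp-\Omega_3z),\qquad-2\dot\Omega_\perp=i\beta\Omega_\perp+iz+\dot z .
\end{equation}
At the equilibrium $(\gamma,\Omega)=(e_3,0)$, they linearize to $2\ddot z+ib\dot z-z=0$. So the eigenvalues on $\cO$ are $\pm\lambda\pm ib/4$.

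Besides $\cE$, there is the first integral $I=2\Omega_3+\gamma_3$, associated with rotations about $e_3$. Put $y=1-\gamma_3$. On the unstable manifold we have $\cE=I=1$ and $\bq\cdot\gamma=\beta$, that is,
\[
|\Omega|^2=y,\qquad\Omega_3=\tfrac12y,\qquad\Omega\cdot\gamma=-\tfrac12\beta y .
\]
Now $\dot y^2=(e_3\cdot(\gamma\times\Omega))^2$ is the Gram determinant of $e_3,\gamma,\Omega$. Hence
\[
\dot y^2=y^2\Big(4\lambda^2-\frac{3-b}{2}\,y\Big),\qquad\text{so}\qquad y=\frac{8\lambda^2}{3-b}\sech^2\lambda t
\]
up to a translation in time. The unstable manifold thus consists of homoclinic orbits, and it shrinks to the equilibrium as $b\to\sqrt8$. We fix $b$ so close to $\sqrt8$ that \eqref{upright} holds on it with strict inequalities.

Along these orbits, $|z|^2=y(2-y)$ and
\[
\operatorname{Re}(\bar z\,\Omega_\perp)=\Omega\cdot\gamma-\gamma_3\Omega_3=-\tfrac12y(b-y),
\]
where the bar now denotes complex conjugation. The first equation of \eqref{hor} then gives
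\[
\frac{d}{dt}\arg z=-\frac b4+\frac{(b-2)y}{4(2-y)} .
\]
Using $2(3-b)(2-y)=(b-2)^2+16\lambda^2\tanh^2\lambda t$, we integrate this and find the homoclinic orbits
\[
z_\theta(t)=e^{i\theta}\,\frac{2\lambda}{3-b}\,\big(b-2+4i\lambda\tanh\lambda t\big)\,e^{-ibt/4}\sech\lambda t,\qquad\theta\in\RR/2\pi\mathbb Z .
\]
An integration by parts replaces $4i\lambda\tanh\lambda t$ by $b$ in the integral of $z_\theta$. Therefore
\begin{equation}\label{mel}
\int_\RR z_\theta\,dt=\mathcal Me^{i\theta},\qquad\mathcal M=\frac{4\pi\beta}{3-b}\sech\frac{\pi b}{8\lambda}\neq0 .
\end{equation}

\subsection{The tilted top}

For small $\delta\neq0$, the equilibrium persists as a saddle-focus, and \eqref{top} gives
\[
\dot I=-\delta\gamma_2 .
\]
We apply Melnikov's method for autonomous Hamiltonians \cite{Ro}. Along the unperturbed homoclinic orbits, $d\cE$ and $dI$ are independent, because $y$ is not constant and $z\neq0$. So, within the energy level, $I$ is a coordinate transverse to the unperturbed homoclinic manifold.

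Integrate $\dot I$ along the perturbed unstable and stable manifolds, up to a section through the points $z_\theta(0)$. By \eqref{mel}, the difference between the values of $I$ on the two manifolds is
\[
-\delta\int_\RR\operatorname{Im}z_\theta\,dt+O(\delta^2)=-\delta\mathcal M\sin\theta+O(\delta^2),
\]
with the error measured in $C^1$ with respect to $\theta$. This function has a simple zero. Hence there is a transverse homoclinic orbit, uniformly close to an unperturbed one.

Fix such a $\delta$. Theorem \ref{devaney} gives a hyperbolic set $\Lambda$ that satisfies \eqref{upright} and is a suspension of the full shift. Apply Theorem \ref{main2} to it, and set $\Sigma_\eps=\eps\Theta(\Lambda)$. This set is invariant, by the scaling symmetry of \eqref{euler}. Since $\Lambda$ is compact, $\eps\Theta$ is a homeomorphism onto $\Sigma_\eps$. A continuous time change of a suspension is again a suspension over the same map, and Theorem \ref{main} follows.

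\section{Additional comments}\label{sf}

\subsection{The regularity of the solutions}

The restriction to finite regularity comes from \eqref{shear}. For $\eps>0$, the fluid may slide along the level curves of $r$ with an angular velocity $U$ that varies from curve to curve. This shear produces a commutator of top order, whose constant grows with the number of derivatives. For this reason $\eps_m$ depends on $m$. We do not know whether a fixed metric $g_\eps$ has a horseshoe of $C^\infty$ solutions.

\subsection{The round and flat metrics}

Although $g_\eps$ converges to the round metric, the case $\eps=0$ of \eqref{red} is not a reduction of the Euler equations on the round sphere. The buoyancy term $\{v,r\}$ is the product of a swirl of size $1/\eps$ and a variation of size $\eps$ in the length of the fibres. On the round sphere the Hopf fibres all have the same length, and the term $\bar W'\rho^2$ in \eqref{coercive} loses its lower bound. Our argument therefore says nothing about the round $\SS^3$ or the flat three-torus.

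\subsection{Universality}

Theorem \ref{main2} embeds hyperbolic sets of a single system with two degrees of freedom, and the embedding is only shown to be continuous across orbits. We do not prove a three-dimensional version of the universality theorem of \cite{TdL} for arbitrary flows. Note, however, that the linear theory uses only two facts about the finite-dimensional model: the hyperbolicity in Lemma \ref{one}, and the coercivity \eqref{coercive} on the complementary modes. It would be interesting to find models with more degrees of freedom that have both properties.

\end{document}
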